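\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\ebar}{\overline{\epsilon}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\no}{\mathrm{no}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

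\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{situation}[thm]{Situation}
\numberwithin{equation}{subsection}

\begin{document}
\title[Mazur's dimension conjecture]{Mazur's dimension conjecture up to the archimedean defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rhobar$ be a mod $p$ Galois representation of an arbitrary number field, valued in a split simple adjoint group. Assume that $p$ is large, that $\rhobar$ has large image, and that $\rhobar$ is triangular and generic above $p$. We prove that the dimension of its unrestricted deformation ring exceeds the value predicted by Mazur by at most the archimedean defect $l_0$. For $\GL_n$ over a totally imaginary field, this determines a dimension of order $n^2$ with an error of order $n$. For odd representations of totally real fields it proves the conjecture for every group, including $F_4$ and $E_8$, and gives geometric lifts with no auxiliary ramification. The proof applies a tensor product trick to representations over $\F_q[[t]]$, where there are no Hodge--Tate weights to keep distinct.
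\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{}
The subject of this paper is the size of global Galois deformation rings. Let $K$ be a number field of degree $d$, let $G$ be a split simple adjoint group with Lie algebra $\g$ and Borel subgroup $B$, and let $\rhobar:G_{K,S}\to G(k)$ be a representation over a finite field of characteristic $p$. Let $R$ be its universal deformation ring, with no local conditions imposed, over a $p$-adic ring of integers $\cO$ with uniformiser $\varpi$. Put
\[
\delta=d\dim G-\sum_{v|\infty}h^0(G_{K_v},\g),\qquad l_0=d\dim B-\delta .
\]
Obstruction theory gives $\dim R/\varpi\ge\delta$. Mazur asked, for $\GL_n$, whether this lower bound is always attained \cite[\S1.10]{Maz}. The assertion that it is has become known as the dimension conjecture \cite{Gou}; see \cite{Til} for general groups. For $\GL_1$ it is Leopoldt's conjecture.

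We prove that
\[
\delta\ \le\ \dim R/\varpi\ \le\ \delta+l_0 .
\]
The hypotheses are that $p$ is unramified in $K$ and larger than an explicit bound, that $\g$ is absolutely irreducible over $K(\zeta_p)$, and that above $p$ the representation lands in a Borel subgroup with generic diagonal (Situation \ref{sit} and Definition \ref{def:gen}). There is no assumption of automorphy, self-duality or oddness, and $K$ need not be totally real or CM. Without any hypothesis above $p$ we obtain a weaker bound, still independent of $S$ (Theorem \ref{thm:main}). There are three main consequences.
\begin{enumerate}
\item A complex place contributes $\dim G$ to $\delta$ but only $\rk G$ to $l_0$. For $n$-dimensional representations of a totally imaginary field, the conjectured dimension is $1+dn^2/2$ and our upper bound is $d(n^2+n)/2$ (Corollary \ref{cor:GLn}).
\item If $K$ is totally real and $\rhobar$ is odd, then $l_0=0$ and the conjecture holds. Moreover $R$ is a flat complete intersection, and $\rhobar$ has regular de Rham lifts unramified outside $S$ (Corollary \ref{cor:odd}).
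\item In two cases with $l_0=1$, namely $\GL_2$ over an imaginary quadratic field and $\GL_4$ over $\Q$, the ring $R$ is a complete intersection of the expected Krull dimension, under one more assumption on the image (Corollary \ref{cor:one}).
\end{enumerate}
When $l_0>0$ we fall short of the conjecture itself. Even in (3) we do not show that $R$ is flat over $\cO$.

Upper bounds for these rings have come mainly from automorphy lifting theorems. B\"ockle \cite{Boc} treated odd two-dimensional representations of $G_\Q$ in this way, and Allen \cite{All} treated polarized deformation rings over CM fields. For $\GL_n$ over a CM field one can also patch without a polarization; see \cite{KT}, which explains the relation to Leopoldt's conjecture, and \cite{ACC}. Some other groups can be reached through a representation with distinct weights, as is done for $E_6$ in \cite{E6}. None of this applies to a general number field. Nor does it apply to $F_4$ or $E_8$, every non-trivial representation of which has a repeated weight. In those settings we know of no earlier bound that is independent of $S$, and the known geometric lifts \cite{FKP} ramify at auxiliary primes.

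Here is the argument. As in de Jong's work over function fields \cite{dJ}, a quotient of $R/\varpi$ is shown to be finite by showing that it has no non-constant points over $k[[t]]$. Our central result, Theorem \ref{thm:finite}, says that a residually irreducible orthogonal representation $\tau$ of $G_K$ over $k[[t]]$ has finite image if it is potentially unipotent on inertia above $p$. We apply it to the adjoint representation of a deformation of $\rhobar$. It takes only $d\dim B$ equations to make inertia potentially unipotent, so Krull's height theorem gives the upper bound.

To prove Theorem \ref{thm:finite}, we twist $\tau$ by a quadratic character, induce it to a totally real field, and tensor the result with the $p$-torsion of an elliptic curve. This produces a representation which is symplectic, totally odd and residually irreducible. In characteristic zero the same construction would give repeated Hodge--Tate weights, and no lifting theorem would apply. In characteristic $p$ we show that, after a base change, it lies on the special fibre of an ordinary deformation ring of \emph{regular} weight. That ring is finite over $\cO$ by \cite{BLGGT}.

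Several of these ideas are borrowed. Tensoring with an auxiliary representation in order to reach a lifting theorem is due to Harris \cite{Har}, and was developed in \cite{BLGG} and \cite{BLGGT}. Calegari \cite{Cal1,Cal2} used tensor constructions to study representations that are not odd, and the use of complex conjugation in Corollary \ref{cor:one} follows him. Induction to a totally real subfield is used in a related way by Matsumoto \cite{Mat}. The closest earlier work is that of Allen and Calegari \cite{AC}, who deduce the finiteness of unramified deformation rings from that of ordinary polarized rings by working modulo $p$. The passage from finiteness to the existence of lifts is the method of Khare and Wintenberger \cite{KW}.

Section \ref{sec:notation} fixes notation. Section \ref{sec:ord} contains the local statement about special fibres of ordinary lifting rings, and section \ref{sec:finite} uses it to prove the finiteness theorem. In section \ref{sec:eq} we count the equations needed above $p$. The main theorem and its corollaries are in section \ref{sec:main}.

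\section{Notation}\label{sec:notation}
Throughout, $p$ is an odd prime, and $\cO$ is the ring of integers of a finite extension of $\Q_p$, with uniformiser $\varpi$ and residue field $k$. A \emph{coefficient ring} is a complete Noetherian local $\cO$-algebra $A$ with residue field $k$; its maximal ideal is $\m_A$. All representations and cocycles are continuous, and $h^i=\dim_kH^i$.

We write $G_F$ for the absolute Galois group of a field $F$, and $I_F$ for the inertia group when $F$ is local. For a number field $K$ and a finite set $S$ of finite places, $G_{K,S}$ is the Galois group of the maximal extension unramified outside $S$ and $\infty$. The maximal totally real subfield of $K$ is $K_0$. For $v|p$ we put $d_v=[K_v:\Q_p]$.

The $p$-adic cyclotomic character is $\epsilon$, with Hodge--Tate weight $-1$ and reduction $\ebar$. Square brackets denote Teichm\"uller lifts, and $\langle\epsilon\rangle=\epsilon[\ebar]^{-1}$. We fix $\iota:\Qpbar\cong\mathbb{C}$. For polarized and $\iota$-ordinary automorphic representations, and for their Galois representations $r_{p,\iota}(\pi)$, we follow \cite[\S2.1]{BLGGT}. The group $\mathcal{G}_N=(\GL_N\times\GL_1)\rtimes\Z/2\Z$ and its multiplier character are those of \cite[\S2.1]{CHT}.

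\section{Ordinary points in characteristic $p$}\label{sec:ord}
\subsection{}
Let $L/\Q_p$ be finite, let $N\ge2$, and let $R^\square_L$ be the universal lifting ring of the trivial representation $G_L\to\GL_N(k)$. Call a representation $G_L\to\GL_N(\Qpbar)$ \emph{ordinary of weight $0$} if it is conjugate to an upper triangular representation whose $i$-th diagonal character is an unramified twist of $\epsilon^{1-i}$. Let $R_L^\ord$ be the reduced $\cO$-flat quotient of $R_L^\square$ whose $\Qpbar$-points are the lifts of this kind. This is the ss-ordinary lifting ring of \cite[\S1.4]{BLGGT} with Hodge--Tate weights $0,\dots,N-1$; see also \cite{Ger}.

Since $R^\ord_L$ is defined by its generic fibre, we need an argument to recognise its points in characteristic $p$. Flatness results of a similar kind, for $L$ of large degree, appear in \cite[\S3]{Tho2}.

\begin{lem}\label{lem:ord}
Suppose that $\zeta_p\in L$ and $[L:\Q_p]\ge N^2$. Let $r:G_L\to\GL_N(k[[t]])$ be a lift of the trivial representation such that $r(I_L)$ consists of unipotent matrices. Then the corresponding map $R_L^\square\to k[[t]]$ factors through $R_L^\ord$.
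\end{lem}
\begin{proof}
\emph{Step 1: a presentation.} Every lift of the trivial representation factors through the maximal pro-$p$ quotient $\Gamma$ of $G_L$, and so does $\epsilon$. By Demushkin's theorem \cite[\S\S III.9, VII.5]{NSW}, $\Gamma$ has generators $x_1,\dots,x_{2g}$, where $2g=[L:\Q_p]+2$, and the single relation
\[
x_1^q(x_1,x_2)(x_3,x_4)\cdots(x_{2g-1},x_{2g})=1 .
\]
Here $(\,,\,)$ is the commutator and $q\ge3$ is a power of $p$. Let $\nu:\Gamma\to\Z_p$ be the maximal unramified quotient.

Let $Q$ be the power series ring over $\cO$ in variables $u_i$ and $X^{(a)}_{ij}$, for $1\le i\le N$, $i<j\le N$ and $1\le a\le 2g$. Let $M_a\in\GL_N(Q)$ be the upper triangular matrix with diagonal entries $\epsilon(x_a)^{1-i}(1+u_i)^{\nu(x_a)}$ and with entries $X^{(a)}_{ij}$ above the diagonal. Substituting the $M_a$ in the relation gives an upper triangular matrix with ones on the diagonal. Call its remaining entries $f_{ij}$, for $i<j$. The ring $C=Q/(f_{ij})$ carries a representation $r_C$. It is universal among upper triangular lifts whose $i$-th diagonal character is an unramified twist of $\epsilon^{1-i}$.

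\emph{Step 2: $C$ is flat over $\cO$.} Work modulo $\varpi$. Let $U$ be the diagonal matrix with entries $u_i$, and let $X^{(a)}$ be the strictly upper triangular matrix with entries $X^{(a)}_{ij}$. The linear term of $M_a-1$ is $Y_a=\nu(x_a)U+X^{(a)}$, and $M_1^q-1=(M_1-1)^q$ has order at least $3$. So, up to terms of order at least $3$, the $f_{ij}$ are the entries of
\[
\sum_{b=1}^g[Y_{2b-1},Y_{2b}].
\]
This expression is invariant under $\Sp_{2g}(k)$ acting on the index $a$. The vector $(\nu(x_a))_a$ is non-zero modulo $p$, and $\Sp_{2g}(k)$ is transitive on non-zero vectors. After a linear change of the variables $X^{(a)}$, the expression therefore becomes
\[
[U+X^{(1)},X^{(2)}]+\sum_{b=2}^g[X^{(2b-1)},X^{(2b)}].
\]

Since $2g-2\ge N^2$, we can assign distinct indices $b(i,j)\ge2$ to the pairs $(i,j)$ with $j\ge i+2$. Write $E_{ij}$ for the matrix units. Consider the linear subspace, with coordinates $z_{ij}$ for $i<j$, on which
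\[
u_N=0,\qquad u_i-u_{i+1}=z_{i,i+1},\qquad X^{(2)}=\sum_iz_{i,i+1}E_{i,i+1},
\]
\[
X^{(2b-1)}=z_{ij}E_{i,i+1},\qquad X^{(2b)}=z_{ij}E_{i+1,j}\qquad\text{for }b=b(i,j),
\]
and every other $X^{(a)}$ vanishes. On this subspace $f_{ij}=z_{ij}^2$ up to terms of order at least $3$, so the $f_{ij}$ cut out an Artinian ring. Thus the $f_{ij}$, the element $\varpi$, and lifts of a basis of the linear forms vanishing on the subspace together form a system of parameters of the regular local ring $Q$. They form a regular sequence in any order, and so $\varpi$ is not a zero divisor in $C$.

\emph{Step 3: conclusion.} By Kolchin's theorem, $r(I_L)$ fixes a non-zero vector over $k((t))$. The group $G_L$ acts on the space of such vectors through the procyclic group $G_L/I_L$, so it has an eigenvector there after a finite extension of scalars. By induction, $r$ preserves a full flag with unramified graded pieces over some finite extension $k'((s))$ of $k((t))$. Saturating the flag, we get $r=\gamma r_0\gamma^{-1}$, where $\gamma\in\GL_N(k'[[s]])$ and $r_0$ is upper triangular with unramified diagonal.

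Let $\cO'/\cO$ be the unramified extension with residue field $k'$. Lift $\gamma$ to $\tilde\gamma\in\GL_N(\cO'[[s]])$, and put $C'=(C\otimes_\cO\cO')[[s]]$. The representation $\tilde\gamma r_C\tilde\gamma^{-1}$ defines a map $R_L^\square\to C'$. Since $\ebar$ is trivial on $G_L$, the representation $r_0$ defines a map $C'\to k'[[s]]$ sending $s$ to $s$. The composite of these two maps classifies $r$.

Every $\Qpbar$-point of $C'$ gives a representation that is ordinary of weight $0$. As $C'[1/p]$ is Jacobson, the kernel of $R_L^\square\to R_L^\ord$ has nilpotent image in $C'[1/p]$. By Step 2 it has nilpotent image in $C'$, and hence it maps to zero in $k'[[s]]$.
\end{proof}

\section{A finiteness theorem}\label{sec:finite}
\subsection{Input from automorphic forms}
We quote two results, in the special cases that we need.

\begin{thm}[{\cite[Theorem 3.1.2]{BLGGT}}]\label{thm:pot}
Let $F_0$ be totally real, let $M/F_0$ be a finite Galois extension, and let $N$ be even. Let $\rbar:G_{F_0}\to\GSp_N(k)$ have multiplier $\ebar^{\,1-N}$. Then there are a finite totally real extension $F_1/F_0$, linearly disjoint from $M$, and an $\iota$-ordinary, regular algebraic, cuspidal, polarized automorphic representation $(\pi,\chi)$ of $\GL_N(\A_{F_1})$, such that $\rbar_{p,\iota}(\pi)\cong\rbar|_{G_{F_1}}$ and $\rbar_{p,\iota}(\chi)=1$.
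\end{thm}

\begin{thm}[{\cite[Theorem 2.4.2]{BLGGT}, after \cite{Ger} and \cite{Tho}}]\label{thm:ordfinite}
Let $N$ be even and $p\ge2(N+1)$. Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$, and suppose that $\zeta_p\notin F$. Let $\Sigma$ be a finite set of finite places of $F^+$ which contains the places above $p$ and consists of places split in $F$. Let $(\pi,\chi)$ be an $\iota$-ordinary, regular algebraic, cuspidal, polarized automorphic representation of $\GL_N(\A_F)$, unramified outside $\Sigma$, with $\rbar_{p,\iota}(\chi)=1$. Suppose that $\rbar_{p,\iota}(\pi)$ is irreducible on $G_{F(\zeta_p)}$ and trivial on $G_{F_w}$ for all $w|p$.

Take $\cO$ sufficiently large, and extend $\rbar_{p,\iota}(\pi)$ to a homomorphism $G_{F^+}\to\mathcal{G}_N(k)$ with multiplier $\ebar^{\,1-N}$. Choose a place $\tilde v$ of $F$ above each $v|p$. Consider the deformations which have multiplier $\epsilon^{1-N}$, are unramified on $G_F$ outside $\Sigma$, and factor through $R^\ord_{F_{\tilde v}}$ at each $\tilde v$. Their universal ring is a finite $\cO$-module.
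\end{thm}

\subsection{An auxiliary symplectic representation}
We now turn an orthogonal representation of an arbitrary number field into one to which these results apply.

\begin{lem}\label{lem:aux}
Let $K$ be a number field in which $p$ is unramified. Let $\overline\tau:G_K\to\GL_m(k)$ be absolutely irreducible on $G_{K(\zeta_p)}$, and put $N=2m[K:K_0]$. Then there are a quadratic character $\theta$ of $G_K$ and a representation $\sigma:G_{K_0}\to\GL_2(\F_p)$ with determinant $\ebar^{\,1-N}$ such that
\[
\Ind_{G_K}^{G_{K_0}}(\overline\tau\otimes\theta)\otimes\sigma
\]
is absolutely irreducible on $H=G_{K_0(\zeta_p)}$.
\end{lem}
\begin{proof}
Choose a prime $\mathfrak q\nmid 2p$ of $K_0$ which splits completely in $K$ and above which $\overline\tau$ is unramified. Choose $a\in K$ with valuation $1$ at one prime $\mathfrak Q|\mathfrak q$ and valuation $0$ at the other primes above $\mathfrak q$. Let $\theta$ be the character of $K(\sqrt a)/K$.

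Let $V$ be the space of $\Ind(\overline\tau\otimes\theta)$ over $\overline k$. It is the direct sum of subspaces $gV_1$, for $g\in G_{K_0}/G_K$. A suitable element of an inertia group at $\mathfrak Q$ lies in $H$, acts as $-1$ on $V_1$, and acts as $+1$ on the other summands. So the projector onto $V_1$ lies in the image of $\overline k[H]$.

The extension $K_0(\zeta_p)/K_0$ is totally ramified above $p$, so it is linearly disjoint from $K$. Hence $H$ permutes the summands transitively, and the projectors onto all of them lie in the image of $\overline k[H]$. It follows that a non-zero $H$-stable subspace of $V$ meets $V_1$. It then contains $V_1$, which is irreducible under $G_{K(\zeta_p)}$, and so it is all of $V$.

Let $M_1$ be a number field containing $K_0(\zeta_p)$ such that $G_{M_1}$ acts trivially on $V$. An elliptic curve over $\Q(j)$ with invariant $j$ has geometric mod $p$ monodromy group $\SL_2(\F_p)$. By Hilbert's irreducibility theorem there is therefore an elliptic curve $E/\Q$ for which $G_{M_1}$ has image $\SL_2(\F_p)$ on $E[p]$. Put $\sigma=E[p]\otimes\ebar^{\,-N/2}$, which has determinant $\ebar^{\,1-N}$.

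The image of $\overline k[H]$ in $\End(V)\otimes\End(\sigma)$ contains $1\otimes\End(\sigma)$, because $G_{M_1}\subset H$. It therefore contains $h\otimes1$ for every $h\in H$. By Burnside's theorem it is the whole algebra.
\end{proof}

\begin{thm}\label{thm:finite}
Let $K$ be a number field, and let $\tau:G_K\to\GL_m(k[[t]])$ be unramified at all but finitely many places. Suppose that:
\begin{enumerate}
\item $p$ is unramified in $K$, and $p>4m[K:K_0]+2$;
\item $\tau$ preserves a perfect symmetric bilinear form;
\item the reduction $\overline\tau$ is absolutely irreducible on $G_{K(\zeta_p)}$;
\item for each $v|p$, some open subgroup of $I_{K_v}$ acts by unipotent matrices.
\end{enumerate}
Then $\tau$ has finite image.
\end{thm}
\begin{proof}
We are free to enlarge $\cO$ and $k$. Take $N$, $\theta$ and $\sigma$ as in Lemma \ref{lem:aux}, and put
\[
r=\Ind_{G_K}^{G_{K_0}}(\tau\otimes\theta)\otimes\sigma .
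\]
The first factor preserves a perfect symmetric form, and the second scales an alternating form by $\ebar^{\,1-N}$. So $r$ takes values in $\GSp_N(k[[t]])$, with multiplier $\ebar^{\,1-N}$. By (1) we have $p>2(N+1)$. On an open subgroup of $G_{K_0}$, the representation $r$ is a direct sum of conjugates of $\tau$. Hence (4) holds for $r$ at every place of $K_0$ above $p$.

Let $M/K_0$ be the extension cut out by $\rbar$ and $\ebar$. Theorem \ref{thm:pot}, with $F_0=K_0$, provides $F_1$ and $(\pi,\chi)$. By \cite[Lemma 4.1.2]{CHT}, a solvable extension may be chosen with prescribed completions at finitely many places and linearly disjoint from a given field. So there is a solvable totally real extension $F^+/F_1$, linearly disjoint from $MF_1$, such that for each $v|p$:
\begin{itemize}
\item $\zeta_p\in F^+_v$ and $[F^+_v:\Q_p]\ge N^2$;
\item $\rbar$ is trivial on $G_{F^+_v}$, and $r(I_{F^+_v})$ consists of unipotent matrices.
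\end{itemize}

Let $\Sigma_0$ be a finite set of rational primes which contains $p$ and every prime above which $r$, $\pi$ or $\chi$ ramifies. Let $\Sigma$ be the set of places of $F^+$ above $\Sigma_0$. Choose an imaginary quadratic field, not contained in $MF^+$, in which the primes of $\Sigma_0$ split, and let $F$ be its compositum with $F^+$.

Then $F$ is linearly disjoint from $M$ over $K_0$. So $\zeta_p\notin F$, and $\rbar$ is absolutely irreducible on $G_{F(\zeta_p)}$. The solvable base change of $\pi$ to $F$ is cuspidal, because its Galois representation is irreducible \cite[Lemma 2.2.2]{BLGGT}. It is again $\iota$-ordinary \cite[\S5.1]{Ger}. Thus it satisfies the hypotheses of Theorem \ref{thm:ordfinite}. Let $R_F$ be the resulting finite $\cO$-algebra.

A homomorphism $G_{F^+}\to\GSp_N(A)$ gives a homomorphism $G_{F^+}\to\mathcal{G}_N(A)$ with the same multiplier and the same underlying representation of $G_F$, functorially in $A$ \cite[\S1.1]{BLGGT}. Apply this to $r$. After enlarging $k$, the reduction of the result is conjugate to the extension used to define $R_F$, by \cite[Lemma 2.1.4]{CHT}. By Lemma \ref{lem:ord}, the local conditions above $p$ are satisfied. We obtain a map $R_F\to k[[t]]$.

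The image of this map is a finite ring, so $r(G_F)$ is finite. Therefore $r$ has finite image. Since $\tau\otimes\theta\otimes\sigma$ is a direct summand of $r|_{G_K}$, the same is true of $\tau$.
\end{proof}

\section{Counting local equations}\label{sec:eq}
\subsection{}
In this section $G$ is a split simple adjoint group over $\cO$ with $p>\dim G$, and $P$ is a parabolic subgroup. Let $P\to L_P$ be its reductive quotient, and let $Z$ be the connected centre of $L_P$. Write $\g$, $\fp$, $\fl$ and $\mathfrak z$ for the Lie algebras of the special fibres. Let $\Gamma$ be the absolute Galois group of a finite extension of $\Q_p$, and fix $\rhobar:\Gamma\to P(k)$. Conjugation of lifts always means conjugation by elements which reduce to the identity.

\begin{lem}\label{lem:flag}
Let $A$ be a coefficient ring and let $\rho:\Gamma\to G(A)$ lift $\rhobar$. There is an ideal $I\subset\m_A$, generated by $h^1(\Gamma,\g/\fp)$ elements, such that $\rho\bmod I$ is conjugate into $P(A/I)$.

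Suppose moreover that $H^0(\Gamma,\g/\fp)=0$, and let $A\to A'$ be a map of coefficient rings. Then $\Gamma$ fixes a point of $(G/P)(A')$ lifting the origin if and only if $IA'=0$, and this point is then unique.
\end{lem}
\begin{proof}
Let $D=A[[X_1,\dots,X_e]]$ be the completed local ring of $(G/P)_A$ at the origin of the special fibre, so that $e=\dim\g/\fp$. Let $x$ be the universal point of $(G/P)(D)$. The locus where $x$ is fixed by $\Gamma$ is cut out by the ideal $J\subset\m_D$ generated by the elements $X_i(\rho(\gamma)x)-X_i$.

Modulo $\m_DJ$ we can write $\rho(\gamma)x=x+c(\gamma)$, where $c$ is a cocycle with values in $(\g/\fp)\otimes_kJ/\m_DJ$. The coordinates of the $c(\gamma)$ span $J/\m_DJ$, so the resulting map
\[
(J/\m_DJ)^\vee\longrightarrow Z^1(\Gamma,\g/\fp)
\]
is injective. Hence $J$ is generated by $h^1(\Gamma,\g/\fp)+s$ elements, where $s=e-h^0(\Gamma,\g/\fp)$.

Choose the coordinates so that $H^0(\Gamma,\g/\fp)$ is the subspace $X_1=\dots=X_s=0$ of the tangent space. Modulo $\m_A$, the linear terms of the elements of $J$ span the annihilator of this subspace, which is the span of $X_1,\dots,X_s$. So among our generators of $J$ there are $s$ whose linear terms form a basis of that span. The quotient of $D$ by these $s$ elements and by $X_{s+1},\dots,X_e$ is $A$. Let $I$ be the ideal of $A$ generated by the images of the other $h^1(\Gamma,\g/\fp)$ generators.

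Over $A/I$ there is a fixed point lifting the origin. As $G\to G/P$ is smooth, $\rho\bmod I$ is conjugate into $P(A/I)$. If $H^0(\Gamma,\g/\fp)=0$, then $s=e$ and $D/J=A/I$, which gives the last assertion.
\end{proof}

\begin{lem}\label{lem:levi}
Let $A$ be a coefficient ring with $\varpi A=0$, and let $\rho:\Gamma\to P(A)$ lift $\rhobar$. There is an ideal $I\subset\m_A$, generated by $h^1(\Gamma,\fl)-\dim\mathfrak z$ elements, modulo which $\rho$ maps an open subgroup of inertia into the unipotent radical of $P$.
\end{lem}
\begin{proof}
Let $\rhobar_L$ and $\rho_L$ be the projections to $L_P$. Let $D$ be a miniversal ring for deformations of $\rhobar_L$ to $k$-algebras; it has embedding dimension $h^1(\Gamma,\fl)$. Twisting $\rhobar_L$ by the universal unramified deformation of the trivial homomorphism to $Z$ gives a map
\[
D\to k[[y_1,\dots,y_{\dim\mathfrak z}]].
\]
Our bound on $p$ ensures that $\mathfrak z$ is an $L_P$-stable direct summand of $\fl$. So the unramified classes in $H^1(\Gamma,\mathfrak z)$ inject into $H^1(\Gamma,\fl)$, and the map is surjective. Its kernel is therefore generated by $h^1(\Gamma,\fl)-\dim\mathfrak z$ elements.

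Choose a map $D\to A$ which induces $\rho_L$ up to conjugation, and let $I$ be generated by the images of these elements. Modulo $I$, the homomorphism $\rho_L$ is conjugate to an unramified twist of $\rhobar_L$. It is thus trivial on the intersection of inertia with $\ker\rhobar$.
\end{proof}

\section{Global deformation rings}\label{sec:main}
\subsection{}
We work from now on in the following setting.

\begin{situation}\label{sit}
Let $K$ be a number field of degree $d$, and let $S$ be a finite set of finite places containing those above $p$. Let $G$ be a split simple adjoint group over $\cO$, with Borel subgroup $B$, and let $\g$ be the Lie algebra of $G_k$. Let $\rhobar:G_{K,S}\to G(k)$ be a homomorphism. We assume that:
\begin{enumerate}
\item $p$ is unramified in $K$, and $p>4[K:K_0]\dim G+2$;
\item $\g$ is an absolutely irreducible representation of $G_{K(\zeta_p)}$.
\end{enumerate}
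\end{situation}

Condition (2) holds whenever the image of $\rhobar$ contains the derived group of $G(\F_p)$. It implies that $H^0(G_{K,S},\g)=0$, so $\rhobar$ has a universal deformation ring $R$. This ring is the quotient of a power series ring over $\cO$ in $h^1(G_{K,S},\g)$ variables by $h^2(G_{K,S},\g)$ relations \cite{Maz,Til}. By Tate's global Euler characteristic formula,
\begin{equation}\label{eq:delta}
h^1(G_{K,S},\g)-h^2(G_{K,S},\g)=d\dim G-\sum_{v|\infty}h^0(G_{K_v},\g)=:\delta .
\end{equation}
In particular $\dim R/\varpi\ge\delta$ and $\dim R\ge1+\delta$. If $\dim R=1+\delta$, then $R$ is a complete intersection. As before we put $l_0=d\dim B-\delta$.

\begin{prop}\label{prop:artin}
Let $A$ be a quotient of $R/\varpi$. Suppose that for each $v|p$ some open subgroup of $I_{K_v}$ acts on $\g\otimes_kA$ by unipotent matrices. Then $A$ is Artinian.
\end{prop}
\begin{proof}
The Killing form of $G$ is perfect, because every prime dividing its discriminant is at most $\dim G$. Hence $\mathrm{ad}:\g\to\End(\g)$ is a split injection of $G$-modules; a complement is the orthogonal of the image for the trace form. So the map from the universal deformation ring of the linear representation $\Ad\rhobar$ to $R$ is injective on tangent spaces, and is therefore surjective. Since $\Ad\rhobar$ is absolutely irreducible, its deformation ring is topologically generated by traces \cite[\S1.8]{Maz}. Thus $R$ is topologically generated over $\cO$ by the traces of the adjoint of the universal deformation.

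Suppose that $A$ is not Artinian. Then it has a quotient which is a one-dimensional domain. The normalisation of that domain is $k'[[t]]$ for some finite extension $k'/k$. Let $\tau$ be the adjoint representation of the resulting deformation over $k'[[t]]$. It preserves the Killing form, and it satisfies the hypotheses of Theorem \ref{thm:finite} with $m=\dim G$. So it has finite image, and its traces lie in $k'$. The image of $R$ in $k'[[t]]$ is then contained in $k'$, although it has dimension one. This is a contradiction.
\end{proof}

\begin{defn}\label{def:gen}
We say that $\rhobar$ is \emph{generically triangular above $p$} if for each $v|p$ there is a Borel subgroup $B_v$ with $\rhobar(G_{K_v})\subset B_v(k)$ and with the following property. If $\overline\chi_v:G_{K_v}\to T_v(k)$ is the projection to the torus quotient of $B_v$, then $\alpha\circ\overline\chi_v\notin\{1,\ebar\}$ for every root $\alpha$.
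\end{defn}

Such representations exist for every $G$ and all large $p$. Indeed, any finite group is a Galois group over some totally real field in which $p$ splits completely, with prescribed behaviour above $p$ and $\infty$ \cite[Proposition 3.2]{Cal2}. One may then restrict to suitable extensions of small degree.

\begin{thm}\label{thm:main}
Assume that we are in Situation \ref{sit}.
\begin{enumerate}
\item For each $v|p$, let $P_v$ be a parabolic subgroup with $\rhobar(G_{K_v})\subset P_v(k)$; we allow $P_v=G$. With the notation of section \ref{sec:eq}, and with cohomology taken for $G_{K_v}$, put
\[
e_v=h^0(\g/\fp_v)+h^2(\g/\fp_v)+h^0(\fl_v)-\dim\mathfrak z_v+h^2(\fl_v).
\]
Then
\[
\dim R/\varpi\le\sum_{v|p}(d_v\dim P_v+e_v).
\]
\item If $\rhobar$ is generically triangular above $p$, then
\[
\delta\le\dim R/\varpi\le d\dim B=\delta+l_0 .
\]
\end{enumerate}
\end{thm}
\begin{proof}
Start with the universal deformation over $R/\varpi$. At each place $v|p$ in turn, apply Lemma \ref{lem:flag} and then Lemma \ref{lem:levi}. We obtain a quotient of $R/\varpi$ by
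\[
\sum_{v|p}\bigl(h^1(\g/\fp_v)+h^1(\fl_v)-\dim\mathfrak z_v\bigr)
\]
elements of its maximal ideal. This quotient is Artinian by Proposition \ref{prop:artin}. By Krull's height theorem, the displayed sum is an upper bound for $\dim R/\varpi$.

The local Euler characteristic formula says that $h^1(W)=d_v\dim W+h^0(W)+h^2(W)$. Also $\dim\g/\fp_v+\dim\fl_v=\dim P_v$. Part (1) follows.

For (2), take $P_v=B_v$. The composition factors of $\g/\fp_v$ are characters $\alpha\circ\overline\chi_v$, so $h^0(\g/\fp_v)=0$, and $h^2(\g/\fp_v)=0$ by local duality. The module $\fl_v=\mathfrak z_v$ is trivial, and $h^2(\fl_v)=0$ because $\zeta_p\notin K_v$. Hence $e_v=0$.
\end{proof}

\begin{cor}\label{cor:GLn}
Let $K$ be totally imaginary and $n\ge2$. Let $\rhobar:G_{K,S}\to\GL_n(k)$ be a representation whose projectivisation is as in Situation \ref{sit} and is generically triangular above $p$. Then the universal deformation ring $R_{\rhobar}$ of $\rhobar$ satisfies
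\[
1+\frac{dn^2}{2}\le\dim R_{\rhobar}/\varpi\le\frac{dn^2}{2}+\frac{dn}{2}.
\]
\end{cor}
\begin{proof}
The lower bound is Mazur's. Since $p\nmid n$, a deformation of $\rhobar$ is the same as a deformation of its projectivisation together with one of its determinant. So $R_{\rhobar}=R\,\widehat\otimes_\cO\,\cO[[\Delta]]$, where $\Delta$ is the maximal abelian pro-$p$ quotient of $G_{K,S}$. By class field theory $\Delta$ has rank at most $d$. Now apply Theorem \ref{thm:main} to $\PGL_n$, for which $\dim B=n(n+1)/2-1$.
\end{proof}

\subsection{Cases of equality}
Suppose for the rest of the paper that $\rhobar$ is generically triangular above $p$, and fix the $B_v$. By Lemma \ref{lem:flag}, the deformations whose restriction to each $G_{K_v}$, $v|p$, is conjugate into $B_v$ are classified by a quotient $R^\no$ of $R$ by $d\dim G/B$ elements. This is the nearly ordinary deformation ring.

The uniqueness in that lemma gives well-defined lifts $\chi_v:G_{K_v}\to T_v(R^\no)$ of the $\overline\chi_v$. Let $\Lambda$ be the universal ring for lifts of the restrictions of the $\overline\chi_v$ to the groups $\cO_{K_v}^\times$, taken by local class field theory. The pro-$p$ part of $\cO_{K_v}^\times$ is $\Z_p^{d_v}$, so $\Lambda$ is a power series ring over $\cO$ in $d\rk G$ variables. The $\chi_v$ make $R^\no$ a $\Lambda$-algebra.

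\begin{prop}\label{prop:Lambda}
$R^\no$ is a finite $\Lambda$-module.
\end{prop}
\begin{proof}
Over $R^\no/\m_\Lambda R^\no$, each $\chi_v$ agrees with $\overline\chi_v$ on inertia. So this ring is Artinian by Proposition \ref{prop:artin}, and the topological form of Nakayama's lemma applies.
\end{proof}

We use the following standard fact about ordinary representations; see \cite[\S1]{Nek}. Suppose that a $p$-adic representation of a local Galois group has a filtration on whose graded pieces an open subgroup of inertia acts by $\epsilon^{a_1},\epsilon^{a_2},\dots$, starting from the subobject, with $a_1>a_2>\cdots$. Then it is potentially semistable. If all $a_i-a_{i+1}\ge2$, it is potentially crystalline, since the monodromy operator shifts slopes by $1$.

\begin{cor}\label{cor:odd}
Suppose that $K$ is totally real and that $\rhobar$ is odd, in the sense that $h^0(G_{K_v},\g)=\dim G/B$ for all $v|\infty$. Then:
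\begin{enumerate}
\item $\dim R/\varpi=\delta$, and $R$ is a complete intersection, flat over $\cO$;
\item $R^\no$ is a free $\Lambda$-module of finite positive rank;
\item $\rhobar$ has a lift $G_{K,S}\to G(\overline{\Z}_p)$ which is de Rham with regular Hodge--Tate cocharacters at all places above $p$.
\end{enumerate}
\end{cor}
\begin{proof}
Here $\delta=d\dim B$, so Theorem \ref{thm:main} gives $\dim R/\varpi=\delta$. By \eqref{eq:delta}, the relations defining $R$, together with $\varpi$, form a regular sequence. This proves (1).

The ring $R^\no/\m_\Lambda R^\no$ is Artinian. It is the quotient of the Cohen--Macaulay ring $R$ by
\[
d\dim G/B+d\rk G+1=\dim R
\]
elements, which must therefore form a regular sequence. So the finite $\Lambda$-module $R^\no$ has depth $\dim\Lambda$, and it is free by the Auslander--Buchsbaum formula.

For (3), choose for each $v|p$ a cocharacter $\mu_v$ of $T_v$ which pairs positively with every root in $B_v$. The homomorphisms $[\overline\chi_v]\cdot(\mu_v\circ\langle\epsilon\rangle)$ define a point of $\Lambda$. By (2), it lifts to a $\overline{\Z}_p$-point of $R^\no$. Filter the adjoint of the corresponding lift by the weights of $\mu_v$. The fact recalled above shows that it is potentially semistable at $v$. As $\Ad$ is faithful, the lift is de Rham, and its Hodge--Tate cocharacters are conjugate to $\mu_v^{-1}$.
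\end{proof}

Finally we treat two cases in which $l_0=1$. We need two more published results.

First, let $\eta:G_\Q\to\GO_n(\Qpbar)$ be unramified almost everywhere, with even multiplier, and let $p\ge2(n+1)$. Suppose that $\overline\eta$ is irreducible on $G_{\Q(\zeta_p)}$. Suppose also that $\eta|_{G_{\Q_p}}$ is potentially crystalline, has distinct Hodge--Tate weights and preserves a full flag. Then over some totally real field $\eta$ is attached to a regular algebraic cuspidal automorphic representation of $\GL_n$ \cite[Theorem C and Lemma 1.4.3]{BLGGT}.

Second, if $n$ is even, then complex conjugation has trace $0$ in the Galois representation attached to any such automorphic representation \cite[Theorem 1.1]{CLH}.

\begin{cor}\label{cor:one}
Suppose that $G=\PGL_n$, that $\rhobar$ is the projectivisation of a representation $\rhobar_1:G_{K,S}\to\GL_n(k)$, and that one of the following holds.
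\begin{enumerate}
\item[(a)] $n=2$, the field $K$ is imaginary quadratic, $p$ splits in $K$, and the tensor induction of $\rhobar_1$ to $G_\Q$ is absolutely irreducible on $G_{\Q(\zeta_p)}$.
\item[(b)] $n=4$, $K=\Q$, complex conjugation has trace $0$ in $\rhobar_1$, and $\wedge^2\rhobar_1$ is absolutely irreducible on $G_{\Q(\zeta_p)}$.
\end{enumerate}
Then $R$ is a complete intersection of Krull dimension $1+\delta$, and $\dim R^\no=\dim\Lambda-1$.
\end{cor}
\begin{proof}
In case (a) we have $\delta=3$ and $d\dim B=4$. In case (b) we have $\delta=8$ and $d\dim B=9$. So in both cases
\[
\dim R^\no\ge\dim R-d\dim G/B\ge1+\delta-d\dim G/B=\dim\Lambda-1 .
\]
It suffices to show that $\dim R^\no<\dim\Lambda$, for then both inequalities are equalities. Suppose otherwise. By Proposition \ref{prop:Lambda}, the map $\Spec R^\no\to\Spec\Lambda$ is then surjective.

Since $p\nmid n$, we may regard $R$ as classifying deformations of $\rhobar_1$ with determinant $[\det\rhobar_1]$. Choose for each $v|p$ integers $a_{v,1},\dots,a_{v,n}$ with sum zero. By surjectivity there is a lift $\rho$ of $\rhobar_1$ to $\overline{\Z}_p$ which is upper triangular at each $v|p$, and whose $i$-th diagonal character agrees with $\epsilon^{a_{v,i}}$ on an open subgroup of inertia. Let $c\in G_\Q$ be a complex conjugation.

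In case (a), take $(1,-1)$ at one place above $p$ and $(2,-2)$ at the other. Let $\eta$ be the tensor induction of $\rho$, so that $\eta|_{G_K}=\rho\otimes\rho^c$ and $c$ acts by exchanging the two factors. Then $\eta$ takes values in $\GO_4$, its multiplier is $1$ at $c$, and its Hodge--Tate weights are $\pm1,\pm3$. We have $\tr\eta(c)=2$.

In case (b), take $(7,1,-3,-5)$ and let $\eta=\wedge^2\rho$. Then $\eta$ takes values in $\GO_6$, with multiplier $\det\rho$, and its Hodge--Tate weights are $\pm2,\pm4,\pm8$. The eigenvalues of $\rho(c)$ are $1,1,-1,-1$. So the multiplier is $1$ at $c$, and $\tr\eta(c)=-2$.

In each case $\rho$ is potentially crystalline above $p$. Hence so is $\eta$, and $\eta|_{G_{\Q_p}}$ preserves a full flag. The bound on $p$ in Situation \ref{sit} gives $p\ge2(\dim\eta+1)$. The two results quoted above now give $\tr\eta(c)=0$, which is a contradiction.
\end{proof}

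\end{document}
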